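\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\brh}{\llbracket\hbar\rrbracket}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\gr}{\mathrm{gr}}
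\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pd}{\partial}
\newcommand{\ten}{\otimes}
\newcommand{\hten}{\mathbin{\hat\otimes}}

\begin{document}

\title[The Hodge filtration from quantisation]{The Hodge filtration on vanishing cycles from $(-1)$-shifted deformation quantisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pridham has shown that, once $\hbar$ is inverted, the canonical quantisation of an oriented $(-1)$-shifted symplectic derived Deligne--Mumford stack becomes the perverse sheaf of vanishing cycles. We describe the quantisation without inverting $\hbar$. It has a canonical $V$-filtration, whose associated graded is the Rees complex of the Hodge filtration on the mixed Hodge module of vanishing cycles.

For proper derived schemes, and proper stacks whose coarse space is a scheme, it follows that the cohomology of the quantisation is a free $\C\brh$-module which determines the Hodge filtration. In particular, the coherent cohomology of the orientation has the same dimension as vanishing cycle cohomology in every degree. This extends the Barannikov--Kontsevich theorem to spaces with no global potential, and it applies to arbitrary proper intersections of two smooth algebraic Lagrangians.
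\end{abstract}

\maketitle

\section*{Introduction}

An orientation of a $(-1)$-shifted symplectic derived stack $X$ is a square root $\sL$ of the determinant of its cotangent complex. It gives rise to two cohomology theories: the coherent cohomology of $\sL$, and the cohomology of the perverse sheaf $P$ of vanishing cycles from \cite{BBDJS}. Pridham \cite{Pri19,Pri25} linked them by deforming $\sL$ canonically to a complex $Q$ of $\C\brh$-modules with a connection in the $\hbar$ direction. The main application of \cite{Pri25} identifies $Q[\hbar^{-1}]$ with $P(\!(\hbar)\!)$, monodromy included. Gunningham and Safronov \cite{GS} proved a parallel result for DQ-modules on pairs of Lagrangians.

These comparisons discard the lattice $Q\subset Q[\hbar^{-1}]$, and they do not see the Hodge filtration of the mixed Hodge module $H$ which enhances $P$. For proper $X$, they give only the inequality $\dim \rH^i(X,\sL)\ge \dim \rH^i(X,P)$. When $X$ is the critical locus of a global function, equality is the theorem of Barannikov and Kontsevich; proofs appear in \cite{Sab99,OV}, and a generalisation in \cite{Moc}. For Lagrangians meeting in a compact K\"ahler \emph{manifold}, equality is due to Mladenov \cite{Mla24}, whose subsequent work \cite{Mla26} also assumes clean intersection.

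Here we describe the lattice. For $X$ a separated derived Deligne--Mumford stack of finite type, Theorem \ref{sheafthm} gives a canonical filtration $V$ on $Q$ with
\[
\gr_V^{\alpha+p}Q\simeq F_p\DR(H_\alpha),\qquad \alpha\in(-1,0],\ p\in\mathbb{Z},
\]
where $H_\alpha$ are the generalised monodromy eigenspaces of $H$ and $F$ is the Hodge filtration. When $X$ is proper and its coarse space is a scheme, Theorem \ref{properthm} shows that $\rH^i(X,Q)$ is free over $\C\brh$, so that
\[
\dim \rH^i(X,\sL)=\dim \rH^i(X,P)\quad\text{for all } i.
\]
It also recovers the Hodge filtration on $\rH^i(X,P)$ from this lattice, by the formula which Varchenko \cite{Var} and Scherk--Steenbrink \cite{ScSt} found for isolated singularities. Corollary \ref{lagcor} computes the Ext groups between square roots of the canonical bundles of two algebraic Lagrangians, however singular their proper intersection may be.

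On a single critical chart, the filtration is Saito's microlocal $V$-filtration \cite{Sai94}, and the idea of deducing degeneration from Hodge modules of vanishing cycles is Sabbah's \cite{Sab99}. Our contribution is to globalise the filtration. The difficulty is that $Q$ is glued only up to coherent homotopy, by operators such as $\exp(\hbar\pd_z^2)$ which do not respect the $\sD$-modules used to define $V$. We handle these with a form of the Kashiwara--Malgrange uniqueness argument (Proposition \ref{uniqueprop}). The higher homotopies then preserve $V$ for degree reasons (Corollary \ref{functcor}).

\smallskip
There are three sections. Section \ref{modelsn} states what we use from \cite{Pri25} and puts quantisations in a local standard form. Section \ref{Vsn} constructs the filtration. Section \ref{hodgesn} compares it with the Hodge module and treats the proper case.

\section{Quantised models}\label{modelsn}

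Throughout, $X$ is a separated derived Deligne--Mumford stack of finite type over $\C$, with a $(-1)$-shifted symplectic structure and an orientation $\sL$. Sheaves live on the analytification of the underived truncation $\pi^0X$. Subscripts on complexes denote chain degree, and $\sD$-modules are right modules unless otherwise stated.

\subsection{Models and extensions}

\begin{definition}
A \emph{model} over an \'etale chart $Z\to X$ consists of:
\begin{itemize}
\item a closed embedding of $\pi^0Z$ in a complex manifold $U$;
\item a CDGA $(A,\delta)$, locally free over $A_0=\sO_U$ on finitely many generators of positive degree;
\item a locally free $A$-module $L$ of rank one, generated in degree $0$;
\item an equivalence $(A,L)\simeq(\sO_X,\sL)|_Z$.
\end{itemize}
We restrict all of these sheaves to $\pi^0Z$. A morphism of models $(A,L)\to(A',A'\ten_AL)$ is an \emph{extension} if $U'\to U$ is a submersion and $A'$ is locally free as a graded-commutative algebra over $\sO_{U'}\ten_{\sO_U}A$.
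\end{definition}

Let $\sD_{\le i}(L)$ be the complex of differential operators of order at most $i$ on the $A$-module $L$, and put
\[
R:=\prod_{i\ge0}\hbar^i\sD_{\le i}(L),\qquad \fg:=\prod_{i\ge1}\hbar^i\sD_{\le i+1}(L)\subset\hbar^{-1}R.
\]
Then $R/\hbar R$ is graded-commutative, and $[\fg,R]\subset R$.

\begin{definition}
A \emph{quantisation} of the model is a Maurer--Cartan element $(\Delta,D)$ of the DGLA $\fc_A:=\mathrm{cocone}(\hbar\pd_\hbar\colon\fg\to\hbar^{-1}R)$. Thus $\bd:=\delta+\Delta$ is a differential on $Q:=L\brh$, and it commutes with the connection $\theta:=\hbar\pd_\hbar+D$ on $Q^{\loc}:=Q[\hbar^{-1}]$.

Gauge equivalences are generated by conjugation by $e^\gamma$ for $\gamma\in\fg_0$, and by $\theta\mapsto\theta+[\bd,h]$ for $h\in\hbar^{-1}R_1$. A quantisation \emph{with parameters} is a Maurer--Cartan element of $\fc_A\hten\Omega_{[l]}$, where $\Omega_{[l]}$ denotes polynomial forms on the $l$-simplex.
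\end{definition}

The complex $Q$ is derived $\hbar$-complete, since the terms of $L$ are acyclic on Stein open sets. We use the following standard fact (see \cite{Hin}). For a surjection of complete filtered DGLAs whose kernel has acyclic graded pieces, any two Maurer--Cartan lifts of the same element are gauge equivalent under the kernel. In particular, a quantisation with parameters is gauge equivalent to a constant one.

For a finite-dimensional complex $W$ in degrees $\ge0$, the tensor product $A\ten\Sym W$ is always understood analytically, with a basis of $W_0$ giving extra holomorphic coordinates.

\begin{lemma}\label{splitlemma}
Let $A\to A'$ be an extension, and let $\fc_{A,A'}\subset\fc_{A'}$ consist of the operators which preserve $L$. Near any point $x$:
\begin{enumerate}
\item $A'\cong A\ten\Sym W$ with $W$ acyclic;
\item the maps $\fc_A\leftarrow\fc_{A,A'}\to\fc_{A'}$ are filtered quasi-isomorphisms;
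\item every Maurer--Cartan element of $\fc_{A,A'}$ is gauge equivalent to one of the form $(\Delta\ten1,D\ten1)$, by an equivalence which is trivial on $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
The relative cotangent space at $x$ is a finite-dimensional acyclic complex. Choose elements $w_a\in A'$ of positive degree such that the $w_a$ and $\delta w_a$ give a basis for it, and let $W$ be the span of these elements. The map $A\ten\Sym W\to A'$ is an isomorphism on cotangent spaces at $x$. It is therefore an isomorphism near $x$, by the inverse function theorem and Nakayama's lemma.

Writing derivatives along $W$ on the right gives an isomorphism of complexes
\[
\sD_{\le i}(L\ten\Sym W)\cong\bigoplus_k\sD_{\le i-k}(L)\ten\Sym W\ten\Sym^kW^*.
\]
An operator preserves $L$ exactly when its component with $k=0$ lies in $\sD_{\le i}(L)\ten1$. The complexes $\Sym^{>0}W$ and $\Sym^kW^*$, for $k>0$, are contractible. This gives (2), and shows that $\fc_{A,A'}\to\fc_A$ is surjective with contractible kernel, which gives (3).
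\end{proof}

\subsection{The canonical quantisation}\label{canonsn}

A \emph{Darboux chart} is an \'etale local symplectic equivalence of $X$ with the derived critical locus of a function $f$ on a smooth variety $U$, together with an isomorphism $\sL\cong K_U$ of orientations. We normalise $f$ to vanish at the critical points. By \cite[Theorem 5.18]{BBJ}, every point $x$ has such a chart with $\dim U=\dim T_x\pi^0X$, and adding squares gives charts of every larger dimension.

For $m=\dim U$, the associated model is $A_{U,f}=\Sym_{\sO_U}(T_U[1])$ with $L=\Omega^*_U[m]$. It has the quantisation
\begin{equation}\label{darbouxeq}
Q_{U,f}=(\Omega^*_U\brh,\ \hbar d+df\wedge)[m],\qquad \theta|_{\Omega^p}=\hbar\pd_\hbar-\hbar^{-1}f+\tfrac m2-p.
\end{equation}
We take two results from \cite{Pri25}.
\begin{enumerate}
\item[(P1)] \cite[Corollary 2.6, Proposition 4.30]{Pri25}. The canonical exact structure on $X$ has an essentially unique self-dual quantisation $(Q,\theta)$ of $\sL$. On each Darboux chart it is canonically equivalent to \eqref{darbouxeq}.
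\item[(P2)] \cite[Corollary 4.36, Theorem 4.38 and its proof]{Pri25}. There are isomorphisms $Q^{\loc}_{U,f}\cong\phi_f(\C_U[m])\ten\C(\!(\hbar)\!)$, natural for biholomorphisms of pairs $(U,f)$. For charts of the same dimension, they carry the gluing maps of $Q^{\loc}$ to those of $P$. In particular $Q^{\loc}\cong P\ten\C(\!(\hbar)\!)$.
\end{enumerate}
Here $\phi_f$ is normalised to preserve perversity. From now on, every quantisation of a model is assumed to represent the canonical one.

We need an explicit description of the gluing. Choose an affine \'etale atlas $X_0$ on which $\sL$ is trivial and the cotangent complex is a finite complex of free modules. The trivialisation maps the \v Cech nerve $X_\bullet$ to the nerve of $\mathbb{G}_m$. Resolve $\sO(X_\bullet)$ as a semi-cosimplicial algebra over $\sO(\mathbb{G}_m^\bullet)$, by attaching cells to latching objects. Finitely many cells suffice at each level, because the relative cotangent complexes are perfect with trivial reduced class in $K_0$. After analytification, we have models $(A(n),L(n))$ over $X_n$ whose coface maps are extensions.

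For a string $\sigma$ of composable maps between these models, let $\fc_\sigma$ be the DGLA of compatible families of operators. As in \cite[\S2]{Pri19}, the space of quantisations of $X$ is the homotopy limit of the Maurer--Cartan spaces of the $\fc_\sigma$. Strings of fibrations are used there, but by Lemma \ref{splitlemma} strings of extensions give quasi-isomorphic complexes of operators.

A point of the homotopy limit assigns a Maurer--Cartan element of $\fc_{\sigma_0}\hten\Omega_{[l]}$ to each flag $\sigma_0\subset\dots\subset\sigma_l$ of strings, compatibly with faces. Let $t$ run over pairs consisting of a flag and a term $n$ of $\sigma_0$. Then $Q$ is glued from the strict diagram
\begin{equation}\label{diagrameq}
t\longmapsto Q_t:=L(n)\brh\hten\Omega_{[l]}.
\end{equation}
Its arrows $t\to t'$ pass to a subflag and advance $n$ along the string, so they are composites of face restrictions and extensions. Let $Y_t$ be the manifold of the first model in $\sigma_0$. The map $\pi^0X_n\to Y_t$ is locally a closed embedding, and each arrow $t\to t'$ gives a compatible map $Y_t\to Y_{t'}$ for which $Q_t\to Q_{t'}$ is $\sO_{Y_{t'}}$-linear.

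\subsection{Standard forms}

\begin{definition}
A \emph{standard model} is $Q_{U,f}\ten\Sym W$, for $W$ acyclic, with the tensor product differential and the connection $\theta_{U,f}+e$. Here $e$ multiplies $\Sym^kW$ by $k$. A \emph{standard form} for a quantised model is an isomorphism with the model underlying a standard one, together with a gauge equivalence between the two quantisations.
\end{definition}

The operator $e$ is the boundary of the derivation defined by a contraction of $W$, so adding it is a gauge equivalence.

\begin{lemma}\label{formlemma}
Near any point $x$, all models are extensions of one Darboux model. Hence every quantised model has a standard form near $x$.
\end{lemma}
\begin{proof}
Take a Darboux chart of minimal dimension at $x$. The germ of $A_{U,f}$ is free as a graded analytic algebra, so its equivalence with a model $A$ is realised by a morphism $A_{U,f}\to A$. The cotangent space of $A_{U,f}$ at $x$ has zero differential. The morphism is therefore injective on cotangent spaces, so it is an extension. Now apply Lemma \ref{splitlemma} and (P1).
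\end{proof}

In particular, equivalences between quantised models are locally composites of extensions, gauge equivalences, face restrictions and their inverses.

\section{The $V$-filtration}\label{Vsn}

\subsection{Standard models}

Let $B_f:=\sO_U[\hbar^{\pm1}]$, made into a left $\sD_U$-module by $\nabla_i=\pd_{y_i}+\hbar^{-1}\pd_{y_i}f$ in local coordinates $y_i$. Put
\[
\vartheta:=\hbar\pd_\hbar-\hbar^{-1}f,\qquad F_pB_f:=\hbar^{-p-m}\sO_U[\hbar].
\]
This is the microlocalised graph embedding of $\sO_U$, with $\hbar=-\pd_t^{-1}$ and $\vartheta=\pd_tt$. We recall the following from \cite{Sai94} and \cite[\S1.1]{MSS}.

There is an exhaustive decreasing filtration $V$ of $B_f$, indexed discretely by $\Q$, by $\vartheta$-stable $\sD_U$-submodules. It satisfies $\hbar V^\beta=V^{\beta+1}$, and $\vartheta-\beta$ is nilpotent on $\gr_V^\beta$. The filtered $\sD$-module underlying the mixed Hodge module $\phi_f(\Q^H_U[m])$ is
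\[
\bigoplus_{\beta\in(-1,0]}K_U\ten(\gr_V^\beta B_f,F).
\]
In particular, $\gr^F\gr_V^\beta B_f$ is coherent over $\Sym T_U$. When $f=0$, these statements hold with $V$ the $\hbar$-adic filtration.

\begin{definition}
On $(Q_{U,f})_0=K_U\brh$, let $V^\alpha$ be the $\hbar$-adic closure of $K_U\ten(V^{\alpha+m/2}B_f\cap\sO_U[\hbar])$. In degree $k$, put
\[
V^\alpha(Q_{U,f})_k:=\Lambda^kT_U\ten V^{\alpha-k}(Q_{U,f})_0.
\]
In a standard model $Q$, write elements as $\sum_ag_aw^a$, with $w^a$ running over monomials in a basis of $W$. Such an element lies in $V^\alpha Q$ when $g_a\in V^{\alpha-|a|}Q_{U,f}$ for all $a$. Finally, set
\[
V^\alpha Q^{\loc}:=\bigcup_p\hbar^{-p}V^{\alpha+p}Q,\qquad V^\alpha L:=V^\alpha Q/\hbar V^{\alpha-1}Q.
\]
\end{definition}

For any quantised model, let $\cW$ be the algebra of operators on $Q_0$ induced by $R_0$, and put
\[
\cJ:=\{(\bd\circ r)|_{Q_0}: r\in R_1\}\subset\cW,\qquad \cI:=\cJ+\hbar\cW.
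\]
In a standard model, let $z_j$ be a basis of $W_0$, and write
\[
(q_a):=(\hbar\nabla_i,\ z_j),\qquad (x_a):=(y_i,\ -\hbar\pd_{z_j}).
\]
Then $\cJ=\sum_aq_a\cW$, and $[q_a,x_b]$ is $\hbar$ for $a=b$ and $0$ otherwise.

\begin{lemma}\label{stdlemma}
The following hold locally for a standard model.
\begin{enumerate}
\item $V^\alpha Q=Q$ for $\alpha\ll0$, and $V^\alpha Q\cap\hbar Q=\hbar V^{\alpha-1}Q$.
\item The operators $\bd$, $\theta$ and $R$ preserve $V$ on $Q^{\loc}$, with $\theta-\alpha$ nilpotent on $\gr_V^\alpha$. Elements of $R_{>0}$, and of $\cI$ on $Q_0$, raise $V$ by one. Moreover $V^\alpha Q=\sum_k(R_{>0})^kV^{\alpha-k}Q_0$.
\item $V^{\alpha+1}Q_0=\cI\, V^\alpha Q_0$ for $\alpha\gg0$.
\item $V^\alpha L$ is acyclic for $\alpha\gg0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), note that $1\in V^\beta B_f$ for some $\beta$, so $\sO_U[\hbar]\subset V^\beta B_f$, and recall that $\hbar V^\beta=V^{\beta+1}$.

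For (2), the operator $\hbar\nabla_i$ raises $V$ by one, so $\hbar\pd_{y_i}=\hbar\nabla_i-\pd_{y_i}f$ preserves $V$. Multiplication by $z_j$, or by a generator of positive degree, raises $V$ by one, while $\hbar$ times the corresponding derivative preserves $V$. Together with $\hbar$ and holomorphic functions, these operators generate $R$ topologically. On $\Lambda^kT_U\ten(Q_{U,f})_0\cdot w^a$ we have $\theta=\vartheta-\frac m2+k+|a|$. All the statements in (2) follow.

For (3) and (4), the definition of $V$ reduces us to the case $W=0$. Trivialise $K_U$, let $\fa^\alpha:=V^\alpha L_0\subset\sO_U$, and let $J$ be the Jacobian ideal. The quotients $\fa^\alpha/\fa^{>\alpha}$ are the graded pieces of $\gr^F\gr_VB_f$, and the symbol of $\nabla_i$ acts on them as $\pd_{y_i}f$. By coherence, there is an $\alpha_1$ with $\fa^{\alpha+1}=J\fa^\alpha+\fa^{>\alpha+1}$ for all $\alpha\ge\alpha_1$. Iterating,
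\begin{equation}\label{krulleq}
\fa^{\alpha+1}=J\fa^\alpha+\fa^\gamma\qquad\text{for all }\alpha\ge\alpha_1\text{ and }\gamma\ge\alpha+1.
\end{equation}

Let $x$ be a critical point. Some $\fa^\gamma_x$ is contained in the maximal ideal $\fm_x$. Otherwise $\gr_VB_f$, and hence $\phi_f\C$, would have zero stalk at $x$. This is clearly false if $f=0$. If $f\ne0$ it contradicts \cite{AC}, which says that the monodromy of the Milnor fibre at a critical point has Lefschetz number zero.

Since $\hbar\pd_{y_i}$ preserves $V$, part (1) gives $\pd_{y_i}\fa^\alpha\subset\fa^{\alpha-1}$. Hence $\fa_x^{\gamma+n}\subset\fm_x^{n+1}$ for all $n\ge0$. Krull's intersection theorem turns \eqref{krulleq} into $\fa^{\alpha+1}=J\fa^\alpha$ for $\alpha\ge\alpha_1$. This is (3) modulo $\hbar$, and (3) itself follows from (1).

It also shows that $\bigoplus_{\alpha\ge0}\fa^\alpha$ is a coherent graded module over $\sO_U[\xi_1,\dots,\xi_m]$, where $\xi_i$ has degree one and acts as $\pd_{y_i}f$. For $\alpha\ge m$, the complex $V^\alpha L$ is the part of degree $\alpha$ in its Koszul complex. Koszul homology is coherent and is killed by the $\xi_i$, so it vanishes in large degrees. This proves (4).
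\end{proof}

\subsection{Independence of choices}

\begin{proposition}\label{uniqueprop}
All standard forms for a quantised model induce the same filtration $V$.
\end{proposition}
\begin{proof}
Take two standard forms. Use the first to identify $Q$ with a standard model, with filtration $V$ and connection $\theta$. Let $V'$ and $\theta'$ be transported from the second. Gauge transformations normalise $R$ and intertwine the differentials, so both forms give the same $R$, $\cW$, $\cJ$ and $\cI$. By the last formula in Lemma \ref{stdlemma}(2), it is enough to compare $V$ and $V'$ on $Q_0$.

We first show that $\theta'-\theta$ raises $V$ by one on $Q_0^{\loc}$. The derivation $[\theta,-]$ preserves $\hbar\cW$. On the symbol algebra $\cW/\hbar\cW$, it kills each coordinate $x_a$ and fixes each coordinate $q_a$. Hence $[\theta,\cW]\subset\cI$. The same calculation in the second standard form gives $[\theta',\cW]\subset\cI$.

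Now $\theta'-\theta=[\bd,h]$ for some $h\in\hbar^{-1}R_1$, and $\bd$ vanishes on $Q_0$. On $Q_0$ we therefore have $\theta'-\theta=\hbar^{-1}\sum_aq_ar_a$ with $r_a\in\cW$. Then
\[
[\theta'-\theta,x_b]=r_b+\sum_aq_a\,\hbar^{-1}[r_a,x_b]\ \in\ r_b+\cJ.
\]
The left-hand side lies in $\cI$, so $r_b\in\cI$. Both $q_a$ and $r_a$ thus raise $V$ by one, which proves the claim.

It follows that $\theta'$ preserves both filtrations of $Q_0^{\loc}$, with $\theta'-\alpha$ nilpotent on both $\gr_V^\alpha$ and $\gr_{V'}^\alpha$. By Lemma \ref{stdlemma}(1), we can choose $c>0$ so that $V^\alpha Q_0\subset V'^{\,\alpha-c}Q_0$ for all $\alpha$ up to any prescribed bound. Since $\cI$ raises $V'$ by one, Lemma \ref{stdlemma}(3) extends this inclusion inductively to all $\alpha$. It then holds on $Q_0^{\loc}$ as well.

Let $g\in V^\alpha$. There is a polynomial $b$ with roots in $[\alpha,\alpha+c)$ such that
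\[
b(\theta')g\in V^{\alpha+c}\subset V'^{\,\alpha}.
\]
For $\beta<\alpha$, the operator $b(\theta')$ is invertible on $\gr_{V'}^\beta$, so $g$ cannot have a non-zero leading term there. Thus $g\in V'^{\,\alpha}$. By symmetry, $V=V'$.
\end{proof}

Every quantised model therefore has a globally defined filtration $V$.

\begin{corollary}\label{functcor}
Every quantised model with parameters has a canonical filtration $V$, preserved by $\theta$ on $Q^{\loc}$. Gauge equivalences are filtered isomorphisms. Extensions and face restrictions are filtered quasi-isomorphisms.
\end{corollary}
\begin{proof}
Choose a gauge equivalence with a constant family, and transport the filtration $V\hten\Omega_{[l]}$. For this to be well defined, every gauge automorphism $e^\gamma$ of a constant family must preserve $V\hten\Omega_{[l]}$.

Let $\gamma^{(0)}$ be the component of $\gamma$ of form degree zero. At each point of the simplex, $e^{\gamma^{(0)}}$ is a gauge automorphism of a quantised model, so it preserves $V$ by Proposition \ref{uniqueprop}. It is polynomial in the parameters modulo each power of $\hbar$, so it preserves $V\hten\Omega_{[l]}$.

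The remaining factor $e^{-\gamma^{(0)}}e^\gamma$ is the exponential of an element of total degree zero involving only forms of positive degree. Its coefficients lie in $\fg_{>0}\subset\hbar^{-1}R_{>0}$. These preserve $V$, by Lemma \ref{stdlemma}(2). For the same reason, the homotopies $h\in(\hbar^{-1}R\hten\Omega_{[l]})_1$ preserve $V$, and hence so does $\theta$.

The statements about gauge equivalences and faces are now immediate. For an extension, we may pass to a constant family. Lemma \ref{splitlemma} then identifies the extension locally with the inclusion of a standard model $Q$ in a standard model $Q\ten\Sym W'$. This is a filtered quasi-isomorphism because $\Sym^kW'$ is acyclic for $k>0$.
\end{proof}

\subsection{The associated graded}

\begin{definition}
Put $G^\alpha:=\gr_V^\alpha Q^{\loc}$, and let $F_pG^\alpha$ be the image of $V^\alpha Q^{\loc}\cap\hbar^{-p}Q$.
\end{definition}

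By Lemma \ref{stdlemma}(1), multiplication by $\hbar^p$ gives
\begin{equation}\label{reeseq}
F_pG^\alpha\cong\gr_V^{\alpha+p}Q,\qquad \gr^F_pG^\alpha\cong\gr_V^{\alpha+p}L.
\end{equation}
For a Darboux model, $(G^\alpha,F)$ is the filtered Spencer complex of $K_U\ten\gr_V^{\alpha+m/2}B_f$, with $F$ shifted by $m$.

We recall from \cite[\S2.2]{Sai88} that a map of filtered $\sO_Y$-modules is a \emph{filtered differential morphism} if its $k$-fold commutators with functions lower $F$ by $k$, for all $k\ge0$. A complex $K$ of such morphisms induces a complex $K\ten_{\sO_Y}\sD_Y$ of filtered $\sD_Y$-modules. This construction preserves filtered quasi-isomorphisms, and there is a natural filtered quasi-isomorphism $\DR_Y(K\ten\sD_Y)\to K$, where $\DR_Y$ is the Spencer complex.

We also use that a Hodge module supported on $\pi^0X$ has an underlying filtered $\sD_Y$-module for each local embedding $\pi^0X\to Y$. These correspond to one another under filtered direct image along any compatible map $Y\to Y'$ \cite[2.1.20, 3.2.6]{Sai88}. We call such a system a \emph{filtered $\sD$-module on $X$}.

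\begin{proposition}\label{grprop}
Take a quantised model with parameters, and a map from its manifold to a manifold $Y$ which is locally a closed embedding on $\pi^0X$. Then $(G^\alpha,F)$ is a filtered differential complex on $Y$, and $G^\alpha\ten\sD_Y$ is a filtered resolution of a filtered $\sD_Y$-module in degree zero.

A standard form identifies this module locally with the direct image of $K_U\ten\gr_V^{\alpha+m/2}B_f$, with $F$ shifted by $m$. Gauge equivalences, extensions and face restrictions induce isomorphisms of the resulting filtered $\sD$-modules on $X$.
\end{proposition}
\begin{proof}
For a standard model, $G^\alpha=G^\alpha_{U,f}\ten\Sym(\hbar^{-1}W)$, with $\hbar^{-1}W$ in filtration level one. The functions $z_j$ act as zero, and the inclusion of $G^\alpha_{U,f}$ is a linear filtered quasi-isomorphism. The complex $G^\alpha_{U,f}\ten\sD_Y$ computes the filtered direct image of the stated module. That module is a summand of a Hodge module up to a shift of $F$, and $U\to Y$ is an embedding on its support. So the direct image is strict and lies in degree zero. The same holds for constant families.

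It remains to show that a gauge transformation $u=e^\gamma$ induces a filtered differential morphism on $G^\alpha$. Write $R$ also for $R\hten\Omega_{[l]}$. This algebra preserves $V$, since it does so in a standard form and gauge transformations normalise it. For a function $a$ we have
\[
[u,a]=p_au,\qquad p_a:=uau^{-1}-a\in\prod_{i\ge1}\hbar^i\sD_{\le i}(L)\hten\Omega_{[l]}.
\]
The operator $p_a$ lies in $R$ and maps $Q$ into $\hbar Q$, so it lowers $F$ by one on $G^\alpha$. Since $[R,a]\subset\hbar R$, induction gives
\[
[\dots[u,a_1],\dots,a_k]\in(p_{a_1}\cdots p_{a_k}+\hbar R)\,u.
\]
The ideal $\hbar R$ acts as zero on $G^\alpha$. Hence this commutator lowers $F$ by $k$, as required.

Every differential is locally conjugate to a standard one by such a $u$, which gives the first two statements. Extensions and face restrictions are linear, and by Corollary \ref{functcor} and \eqref{reeseq} they are filtered quasi-isomorphisms on $G^\alpha$.
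\end{proof}

\section{Hodge modules of vanishing cycles}\label{hodgesn}

\subsection{Comparison with \cite{BBDJS}}

By \cite[Theorem 6.9]{BBDJS} and \'etale descent, $P$ underlies a mixed Hodge module $H$ with monodromy. On a Darboux chart of even dimension $m$, it is the Tate twist $\phi_f(\Q_U^H[m])(m/2)$. The perverse sheaf is also defined for analytic charts, and for a biholomorphism $\Phi$ of charts its gluing map is $\pm\Phi_*$, with the sign determined by the orientation.

The filtered $\sD$-module underlying $H$ splits as $\bigoplus_{\alpha\in(-1,0]}H_\alpha$. On a chart of even dimension,
\[
H_\alpha=K_U\ten(\gr_V^\alpha B_f,F)(m/2),
\]
with nilpotent monodromy operator $N=\vartheta-\alpha$. Since $\hbar^{m/2}$ identifies $\gr_V^\alpha B_f$ with $\gr_V^{\alpha+m/2}B_f$, we have
\begin{equation}\label{localeq}
(G^\alpha_{U,f},F)\cong\DR_U(H_\alpha,F),\qquad\text{with }\theta-\alpha\text{ corresponding to }N.
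\end{equation}
The Spencer complexes for the various local embeddings are related by natural filtered quasi-isomorphisms, and they glue to a filtered complex $\DR(H_\alpha,F)$ on $X$.

We will work with charts of one fixed even dimension, which avoids any use of the Thom--Sebastiani isomorphism for Hodge modules. The following standard lemma makes this possible.

\begin{lemma}\label{moserlemma}
Two Darboux charts of the same dimension at $x$ are related by a germ of a biholomorphism $\Phi\colon U\to U'$, with $f'\circ\Phi=f$, which is the identity on $\pi^0X$.
\end{lemma}
\begin{proof}
Splitting off squares, we may assume that $f,f'\in\fm_x^3$. Both charts then have minimal dimension, so the identity of $\pi^0X$ extends to a biholomorphism. We may thus take $U=U'$, with a common Jacobian ideal $J$.

The two charts induce the same d-critical structure \cite[Theorem 6.6]{BBJ}, so $j:=f'-f\in J^2$. The second derivatives of $f$ vanish at $x$, so the first derivatives of $j$ lie in $\fm_xJ$. Hence $f+sj$ has Jacobian ideal $J$ for all $s$, and $j=-v_s(f+sj)$ for vector fields $v_s$ with coefficients in $J$. Their flow fixes $\pi^0X$ and carries $f$ to $f'$.
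\end{proof}

\begin{lemma}\label{detectlemma}
Let $u\colon Q^{\loc}_{U,f}\to Q^{\loc}_{U',f'}$ be a morphism in the $V$-filtered derived category of sheaves of vector spaces. If the underlying unfiltered morphism is zero, then $\gr_V^\alpha u=0$ for all $\alpha$.
\end{lemma}
\begin{proof}
For either Darboux model, the cokernel of $V^\beta Q\to V^\beta Q^{\loc}$ has an exhaustive increasing filtration with quotients $V^{\beta+p}L$, for $p\ge1$. By Lemma \ref{stdlemma}(4), the map is a quasi-isomorphism for $\beta\gg0$. The complex $V^\beta Q$ is derived $\hbar$-complete, since it contains $\hbar^nQ$ for some $n$. As $V^{\beta+1}Q^{\loc}=\hbar V^\beta Q^{\loc}$, the filtration on $Q^{\loc}$ is derived complete. It is also exhaustive.

For large $k$, the operator $(\theta-\alpha)^k$ is therefore zero on $G^\alpha$ and a quasi-isomorphism on both $V^{>\alpha}Q^{\loc}$ and $Q^{\loc}/V^\alpha$. It commutes with the connecting morphisms
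\[
G^\alpha\to V^{>\alpha}Q^{\loc}[1],\qquad Q^{\loc}/V^\alpha\to G^\alpha[1],
\]
so these vanish. We obtain a section $s\colon G^\alpha\to V^\alpha Q^{\loc}$ on the source and a retraction $r\colon Q^{\loc}/V^{>\alpha}\to G^\alpha$ on the target. Then $\gr_V^\alpha u=r\circ u\circ s$ factors through the unfiltered morphism.
\end{proof}

\begin{theorem}\label{sheafthm}
The canonical quantisation $Q$ of $(X,\sL)$ has a canonical decreasing filtration $V$, indexed discretely by $\Q$, with $\hbar V^\alpha\subset V^{\alpha+1}$. For $\alpha\in(-1,0]$ there are isomorphisms
\[
(\gr_V^\alpha Q^{\loc},F)\simeq\DR(H_\alpha,F)
\]
in the filtered derived category, under which $\theta-\alpha$ corresponds to $N$.

Thus $\gr_V^{\alpha+p}Q\simeq F_p\DR(H_\alpha)$, with $\hbar$ inducing the inclusions $F_p\to F_{p+1}$. The induced filtration of $\sL$ is locally finite up to quasi-isomorphism, with $\gr_V^{\alpha+p}\sL\simeq\gr^F_p\DR(H_\alpha)$.
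\end{theorem}
\begin{proof}
By Corollary \ref{functcor}, \eqref{diagrameq} is a diagram of filtered complexes whose arrows are filtered quasi-isomorphisms. It therefore glues to a filtration on $Q$. This involves no choices on any model, and any two diagrams \eqref{diagrameq} embed in a third, so the filtration is canonical.

Let $M_t$ be the filtered $\sD_{Y_t}$-module given by Proposition \ref{grprop}. With $\tau$ denoting good truncation to non-negative chain degrees, we have filtered quasi-isomorphisms
\[
G_t^\alpha\longleftarrow\DR_{Y_t}\bigl(\tau(G^\alpha_t\ten_{\sO_{Y_t}}\sD_{Y_t})\bigr)\longrightarrow\DR_{Y_t}(M_t).
\]
These are strictly natural in $t$, via the maps $Y_t\to Y_{t'}$. Hence the $M_t$ form a filtered $\sD$-module $M$ on $X$, and $(G^\alpha,F)\simeq\DR(M,F)$ globally. It remains to identify $M$ with $H_\alpha$. Isomorphisms of filtered $\sD$-modules form a sheaf of sets, so no higher coherence is involved.

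Fix an even integer $m$ at least as large as all the embedding dimensions of $\pi^0X$, and take a Darboux chart $(U,f)$ of dimension $m$. The canonical equivalence $Q\simeq Q_{U,f}$ is locally a composite of the maps in Proposition \ref{grprop} and their inverses. With \eqref{localeq}, it gives local isomorphisms
\[
\psi_{U,f}\colon(M,F)\to(H_\alpha,F).
\]
The de Rham functor is faithful on regular holonomic modules. By Lemma \ref{detectlemma}, $\psi_{U,f}$ therefore depends only on the unfiltered isomorphism $Q^{\loc}\simeq Q^{\loc}_{U,f}$.

Let $(U',f')$ be a second chart of dimension $m$, and choose $\Phi$ as in Lemma \ref{moserlemma}. The gluing map for $P$ is locally $\varepsilon\Phi_*$ for a sign $\varepsilon$, so the same is true of $H_\alpha$. By (P2), the gluing map $Q^{\loc}_{U,f}\to Q^{\loc}_{U',f'}$ is also $\varepsilon\Phi_*$ as an unfiltered morphism. Both this gluing map and $\varepsilon\Phi_*$ are $V$-filtered, so Lemma \ref{detectlemma} shows that they agree on $G^\alpha$. By faithfulness again, $\psi_{U,f}=\psi_{U',f'}$ on the overlap. The local isomorphisms thus glue.

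The statement about $N$ is an equality of morphisms of perverse sheaves, so it follows from \eqref{localeq}. The remaining statements follow from \eqref{reeseq} and Lemma \ref{stdlemma}(1),(4).
\end{proof}

\subsection{Proper stacks: degeneration and Brieskorn lattices}

Now assume that $\pi^0X$ is proper and that its coarse moduli space $\bar X$ is a scheme. This covers all proper derived schemes. By GAGA, $\rH^*(X,\sL)$ may be computed algebraically or analytically. Write $\rH^i(X,H_\alpha):=\rH^i(X,\DR(H_\alpha))$, so that $\rH^i(X,P\ten\C)=\bigoplus_\alpha\rH^i(X,H_\alpha)$.

\begin{lemma}\label{strictlemma}
The maps $\rH^i(X,F_p\DR(H_\alpha))\to\rH^i(X,H_\alpha)$ are injective, and their images form the Hodge filtration.
\end{lemma}
\begin{proof}
For schemes this is Saito's strictness theorem \cite[2.14, 2.15, 4.3]{Sai90}, which passes from projective to proper varieties by Chow's lemma.

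In general, let $\pi\colon\pi^0X\to\bar X$ be the coarse space map. \'Etale locally on $\bar X$ we have $\pi^0X=[Z/\Gamma]$, with $\Gamma$ a finite group and $q\colon Z\to\bar X$ finite. The coinvariants $(q_*H)_\Gamma$ descend to a mixed Hodge module $\pi_*H$ on $\bar X$.

Embed the chart of $\bar X$ in a smooth variety $Y$, and embed $Z$ equivariantly in $Y\times E$ for a representation $E$ of $\Gamma$. Since $q$ is finite, the natural map $(q_*\DR_{Y\times E}H)_\Gamma\to\DR_Y(\pi_*H)$ is a filtered quasi-isomorphism, by \cite[2.3.7]{Sai88} and \cite[2.14]{Sai90}. The same holds for products of such embeddings on multiple overlaps, and these maps commute with the projections. Thus $\mathbf{R}\pi_*\DR(H,F)\simeq\DR(\pi_*H,F)$, and the result follows from the case of the scheme $\bar X$.
\end{proof}

\begin{theorem}\label{properthm}
Let $X$ be an oriented $(-1)$-shifted symplectic derived Deligne--Mumford stack, proper over $\C$, whose coarse space is a scheme. Put $\bH^i:=\rH^i(X,Q)$.
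\begin{enumerate}
\item The $\C\brh$-module $\bH^i$ is free, with $\bH^i/\hbar\bH^i=\rH^i(X,\sL)$. Hence
\[
\dim\rH^i(X,\sL)=\dim\rH^i(X,P)\quad\text{for all }i.
\]
\item Let $V$ be the Kashiwara--Malgrange filtration of the connection $(\bH^i[\hbar^{-1}],\theta)$. This is the filtration by $\theta$-stable lattices with $\hbar V^\beta=V^{\beta+1}$ and $\theta-\beta$ nilpotent on $\gr_V^\beta$. For $\alpha\in(-1,0]$ we have $\gr_V^\alpha\cong\rH^i(X,H_\alpha)$, and the Hodge filtration is
\[
F_p\rH^i(X,H_\alpha)=\bigl((V^\alpha\cap\hbar^{-p}\bH^i)+V^{>\alpha}\bigr)/V^{>\alpha}.
\]
\item The space $\rH^i(X,\sL)$ has a canonical finite filtration with graded pieces $\gr_V^{\alpha+p}\rH^i(X,\sL)\cong\gr^F_p\rH^i(X,H_\alpha)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The complex $\mathbf{R}\Gamma(X,Q)$ is derived $\hbar$-complete, and its reduction $\mathbf{R}\Gamma(X,\sL)$ has finite-dimensional total cohomology. It is therefore perfect over $\C\brh$. By compactness, inverting $\hbar$ commutes with $\mathbf{R}\Gamma$, so (P2) shows that $\bH^i$ has rank $\dim\rH^i(X,P)$. If $n_i$ is the minimal number of generators of its torsion submodule, then
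\[
\dim\rH^i(X,\sL)=\dim\rH^i(X,P)+n_i+n_{i+1}.
\]

By compactness again, the filtration of $\sL$ in Theorem \ref{sheafthm} is finite up to quasi-isomorphism. Together with Lemma \ref{strictlemma}, this gives
\[
\dim\rH^i(X,\sL)\le\sum_{\alpha,p}\dim\rH^i(X,\gr^F_p\DR(H_\alpha))=\dim\rH^i(X,P).
\]
So all $n_i$ vanish, which proves (1). Moreover equality holds for every $i$, so the spectral sequence of $(\sL,V)$ degenerates. This proves (3), and shows that each map $\rH^i(X,V^\beta\sL)\to\rH^i(X,\sL)$ is injective.

We next show that $\rH^i(X,V^\beta Q)\to\bH^i$ is injective. This is clear for $\beta\ll0$, so assume it for $\beta-1$. Consider the exact sequence
\[
\rH^i(X,V^{\beta-1}Q)\xrightarrow{\ \hbar\ }\rH^i(X,V^\beta Q)\longrightarrow\rH^i(X,V^\beta\sL).
\]
A class $c$ in the middle which vanishes in $\bH^i$ also vanishes in $\rH^i(X,\sL)$, and hence in $\rH^i(X,V^\beta\sL)$. So $c=\hbar c'$. Since $\bH^i$ is torsion-free, $c'$ vanishes in $\bH^i$, and then $c'=0$ by induction.

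The groups $\rH^i(X,V^\beta Q)$ therefore filter $\bH^i$, with graded pieces $\rH^i(X,F_0G^\beta)$. For $\beta\gg0$ we have $V^\beta Q\simeq V^\beta Q^{\loc}$, as in the proof of Lemma \ref{detectlemma}. Multiplying by powers of $\hbar$, we see that every $\rH^i(X,V^\beta Q^{\loc})$ is a lattice in $\bH^i[\hbar^{-1}]$. These lattices are $\theta$-stable, with graded pieces $\rH^i(X,G^\beta)$, on which $\theta-\beta$ is nilpotent by Theorem \ref{sheafthm}. So they form the Kashiwara--Malgrange filtration.

By Theorem \ref{sheafthm} and Lemma \ref{strictlemma}, the filtered inclusion $\bH^i\to\bH^i[\hbar^{-1}]$ is injective on graded pieces. It is therefore strict, meaning that $\bH^i\cap V^\beta=\rH^i(X,V^\beta Q)$. Taking $\beta=\alpha+p$ and dividing by $\hbar^p$, the image of $V^\alpha\cap\hbar^{-p}\bH^i$ in $\gr_V^\alpha$ is $\rH^i(X,F_pG^\alpha)$. This proves (2).
\end{proof}

\subsection{Lagrangian intersections}

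\begin{corollary}\label{lagcor}
Let $\Lambda_1,\Lambda_2$ be smooth closed Lagrangians in an algebraic symplectic variety $S$ of dimension $2n$, equipped with square roots of their canonical bundles. Assume that $\Lambda_1\cap\Lambda_2$ is proper, and let $P$ be the perverse sheaf of the derived intersection. Then
\[
\dim\mathrm{Ext}^{i+n}_{\sO_S}\bigl(K_{\Lambda_1}^{1/2},K_{\Lambda_2}^{1/2}\bigr)=\dim\rH^i(\Lambda_1\cap\Lambda_2,P)\quad\text{for all }i.
\]
\end{corollary}
\begin{proof}
The derived intersection $X$ is $(-1)$-shifted symplectic \cite[Theorem 2.9]{PTVV}, with orientation $\sL=K_{\Lambda_1}^{1/2}|_X\ten K_{\Lambda_2}^{1/2}|_X$. The normal bundle of $\Lambda_1$ is $\Omega^1_{\Lambda_1}$, so the derived $\sO_S$-dual of $K_{\Lambda_1}^{1/2}$ is $K_{\Lambda_1}^{1/2}[-n]$. The Ext group is therefore $\rH^i(X,\sL)$, and Theorem \ref{properthm} applies.
\end{proof}

\begin{remarks}
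\begin{enumerate}
\item The weight filtration of $H$ is, up to shifts, the monodromy filtration of $N$. Theorem \ref{sheafthm} thus recovers both filtrations of $H$ from the quantisation.
\item For $X=T^*[-1]U$ with orientation $K_U$, Theorem \ref{properthm}(1) is degeneration of the Hodge--de Rham spectral sequence of $U$. This fails for $U=\mathbb{A}^1$ and for the Iwasawa manifold. So properness cannot be dropped, nor can $X$ be an arbitrary compact analytic space.
\item The hypothesis that $\bar X$ be a scheme is used only in Lemma \ref{strictlemma}. We do not treat Artin stacks, whose models have generators of negative chain degree, so that the degree argument of Corollary \ref{functcor} does not apply as it stands.
\end{enumerate}
\end{remarks}

\end{document}
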